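\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\vol}{vol}
\newcommand{\TO}{\mathrm{TO}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tG}{\tilde G}
\newcommand{\tM}{\tilde M}
\newcommand{\tpi}{\tilde\pi}
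\newcommand{\tw}{\tilde w}
\newcommand{\s}{\sigma}

\begin{document}

\title{On base change at parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the base change fundamental lemma for the center of a parahoric Hecke algebra of an arbitrary connected reductive $p$-adic group. The group may be ramified and need not be quasi-split. We also prove Rapoport's conjecture that the twisted orbital integrals of a central function vanish at the elements whose norm does not come from the group.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over a finite extension $F$ of $\QQ_p$. Let $E/F$ be the unramified extension of degree $r$, with Frobenius automorphism $\theta$. The norm of $\delta \in G(E)$ is $N\delta=\delta\theta(\delta)\cdots\theta^{r-1}(\delta)$. A parahoric subgroup $K$ of $G(F)$ determines a parahoric subgroup $K_E$ of $G(E)$. The centers of the two parahoric Hecke algebras are related by the base change homomorphism
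$$b: \cZ(G(E), K_E) \to \cZ(G(F), K),$$
which is recalled in \S\ref{satake}. We prove the following theorem, with no restriction on $G$, $K$ or $p$.

\begin{thm}\label{main}
Let $\phi \in \cZ(G(E), K_E)$.

(1) The functions $\phi$ and $b(\phi)$ are associated, that is, their stable orbital integrals match at all strongly regular classes.

(2) Let $\delta \in G(E)$. If $N\delta$ is semisimple and is not $G(\bar F)$-conjugate to an element of $G(F)$, then the twisted orbital integral $\TO_{\delta\theta}(\phi)$ is zero.
\end{thm}

Both statements belong to Rapoport's program for the zeta functions of Shimura varieties with parahoric level, where they appear as conjectures (\cite{Ra90} and \cite[\S 10]{Ra05}). The semisimple trace of Frobenius on the nearby cycles is a central function \cite{HR}. Its twisted orbital integrals are weighted point counts on unions of affine Deligne-Lusztig varieties. The work of He and Nie \cite{HN} and of He \cite{He} determines, for all $G$, which of these unions are nonempty. Theorem \ref{main} expresses the stable sums of the point counts by orbital integrals on $G(F)$, again for all $G$.

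Part (1) is due to Kottwitz \cite{Ko86a} for the unit element. For unramified groups it is due to Clozel \cite{Cl90} and Labesse \cite{La90} when $K$ is hyperspecial, and to Haines \cite{Ha09} for any $K$. Still for unramified groups, it has been extended to other principal series blocks \cite{Li} and to function fields \cite{Fe}, \cite{BI}. Part (2) has content mainly for groups which are not quasi-split. For inner forms of general linear groups it follows from work of Waldspurger (see \cite{Ra90}), Shen \cite{Sh}, and Chi and Haines \cite{CH}.

\

We deduce part (1) from a statement on characters (Theorem \ref{main'}): lifting a stable character of the quasi-split inner form creates no new Satake parameters. A recent theorem of Hansen \cite{Han} then reduces part (1) to the unit element. Comparing two sides of a transfer through their Jacquet modules is an idea of \cite{Cl90}, \cite{La90}, \cite{Hal} and \cite{LMW}, and elliptic constituents of unitary principal series already appear as the obstruction in the last two papers. What we have to do is to find, for an arbitrary group, the Iwahori-spherical twisted characters that no Jacquet module detects. They turn out to be governed by superbasic automorphisms of affine Dynkin diagrams, as is the maximal acceptable element in \cite{HN}.

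Section 1 collects the results that we quote. Section 2 treats the unit element and proves part (2). In section 3 we reduce part (1) to two propositions on characters with vanishing Jacquet modules. The first is reduced to the superbasic case in section 4 and proved in section 5. The second concerns anisotropic groups and is proved in section 6. The Appendix gives a consequence for acceptable elements.

\section{Preliminaries}

\subsection{}\label{norm} We write $L$ for the completed maximal unramified extension of $F$, $\s$ for its Frobenius automorphism and $\Gamma_0$ for the inertia group. Let $G^*$ be the quasi-split inner form of $G$, with a Borel pair $(B^*, T^*)$ over $F$. Let $\fc_G=G^*/\!/G^*$ be the adjoint quotient. The natural maps from $G$ and from $G^*$ to $\fc_G$ are defined over $F$, and both are denoted by $c_G$.

Set $\tG=G(E)\theta \subseteq G(E) \rtimes \Gal(E/F)$. It is the set of $F$-points of a twisted space under $\Res_{E/F} G$. We identify functions on $G(E)$ with functions on $\tG$. For $x=\delta\theta$ we have $x^r=N\delta$, and we set
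$$\cN_G(x)=c_G(x^r) \in \fc_G(F).$$
The case $r=1$ is allowed throughout. In that case $\tG=G(F)$ and $\cN_G=c_G$.

We call $x$ {\it strongly regular} if the centralizer of $x^r$ is a torus. Every strongly regular $y \in \fc_G(F)$ comes from $G^*(F)$ by \cite{Ko82}. The centralizers of the elements over $y$ in $G^*(F)$, in $G(F)$ and in $\tG$ are canonically isomorphic to one $F$-torus $T_y$. We fix a Haar measure on $T_y(F)$ and use it for all of them. For $\phi \in C_c^\infty(\tG)$ we set
$$\SO_y(\phi)=\sum_x \TO_x(\phi),$$
where $x$ runs over the $G(E)$-conjugacy classes in $\cN_G^{-1}(y)$. The sum may be empty. Two functions, each on one of $\tG$, $G(F)$, $G^*(F)$, are {\it associated} if they have the same $\SO_y$ for all strongly regular $y$. The passage from there to singular semisimple classes is a separate and standard matter (see \cite[\S 7]{Cl90} and \cite{La99}), which we do not discuss.

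For a compact group $C$, we denote by $e_C$ its Haar probability measure.

\subsection{}\label{satake} We recall Satake parameters from \cite{Ha15}. Let $M_0$ be a minimal Levi subgroup of $G$ over $E$. A character of $M_0(E)$ is {\it weakly unramified} if it factors through the Kottwitz map $M_0(E) \to \pi_1(M_0)_{\Gamma_0}^{\s^r}$. An irreducible representation $\pi$ of $G(E)$ is Iwahori-spherical if and only if its cuspidal support is $(M_0, \chi)$ with $\chi$ weakly unramified.

Let $M_0^*$ be the standard Levi subgroup of $G^*$ corresponding to $M_0$. Let $\Lambda_E=X_*(T^*)_{\Gamma_0}^{\s^r}$, a quotient of $T^*(E)$, and let $W_E^*$ be the relative Weyl group of $G^*$ over $E$. We pull $\chi$ back to $\Lambda_E$. The {\it Satake parameter} $s(\pi)$ is the $W_E^*$-orbit of the character $\chi\, \delta_{B^* \cap M_0^*}^{-1/2}$ of $\Lambda_E$, where $\delta$ denotes the modulus character.

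Each $z \in \CC[\Lambda_E]^{W_E^*}$ defines an element of the Bernstein center, which acts by $z(s(\pi))$ on Iwahori-spherical $\pi$ and by zero on the other irreducible representations. The map $z \mapsto z e_{K_E}$ is onto $\cZ(G(E), K_E)$, and its kernel consists of the $z$ vanishing at all $s(\pi)$. See \cite[Theorem 1.1]{Ha15} and \cite[\S 11]{Ha14}.

The norm $\Nm=1+\s+\cdots+\s^{r-1}$ maps $\Lambda_E$ to $\Lambda_F$. We define
$$b(z e_{K_E})=\Nm(z) e_K.$$
This is well defined. Indeed, if an Iwahori-spherical representation of $G(F)$ has cuspidal support $(M, \chi)$ and parameter $s$, then $s \circ \Nm$ is the parameter of the representation of $G(E)$ induced from the character $\chi \circ \Nm$ of $M(E)$. For unramified $G$ we recover the homomorphism of \cite{Ha09}.

\subsection{} Let $P$ be a parabolic subgroup of $G$ over $E$, with Levi factor $M$. Let $\tM$ be the set of elements of $\tG$ normalizing $P$ and $M$. If $\tM$ is nonempty, we call $(P, M)$ a {\it twisted pair} and $\tM$ a {\it Levi subspace}.

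In this case the type of $P$ is stable under $\Gal(\bar F/F)$. So we may choose the inner twisting to carry $(P, M)$ to a standard pair $(P^*, M^*)$ of $G^*$ defined over $F$. This identifies the center, the cocenter and the adjoint quotient of $M$ with those of $M^*_E$, and conjugation by any $x \in \tM$ acts on each of them as $\theta$. As $x^r \in M(E)$, we obtain
$$\cN_M: \tM \to \fc_M(F), \qquad x \mapsto c_M(x^r),$$
where $\fc_M=M^*/\!/M^*$. An element of $\tM$ is {\it elliptic} if it is strongly regular for $M$ and lies in no proper Levi subspace of $\tM$.

\subsection{}\label{facts} An irreducible representation $\pi$ of $M(E)$ whose class is fixed by $\tM$ extends to a twisted representation $\tpi$ of $\tM$, uniquely up to a scalar. We also write $\tpi$ for its character, a locally integrable function which is locally constant on the strongly regular set \cite{Cl87}. The characters attached to distinct $\pi$ are linearly independent.

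A {\it virtual character} $\Xi$ is a finite complex linear combination of such characters. The $\pi$ with nonzero coefficient are its {\it constituents}. A {\it component} of $\Xi$ is the sum of all its terms with a given cuspidal support. We call $\Xi$ {\it stable} if it factors through $\cN_M$ on the strongly regular set.

Normalized Jacquet modules $r_P$ and normalized induction are defined for twisted pairs. We use the following facts, for which see \cite{HL}, and also \cite{Ca77}, \cite{Ro88} for (a) and \cite{KR} for (c). They remain true with $\tG$ replaced by a Levi subspace.

(a) Let $a$ be a central element of $M(E)$ which commutes with $\tM$ and strictly contracts the unipotent radical of $P$. Let $\Xi$ be a virtual character of $\tG$ and let $x \in \tM$ be strongly regular for $M$. Then $\Xi(a^k x)=\delta_P^{1/2}(a^k x)\, (r_P \Xi)(a^k x)$ for $k \gg 0$.

(b) The value at a strongly regular $x$ of a character induced from $\tM$ is a linear combination, with positive coefficients, of the values of the inducing character at the conjugates of $x$ in $\tM$.

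(c) If $\phi \in C_c^\infty(\tG)$ is killed by all characters, or by all strongly regular orbital integrals, then it is killed by all invariant distributions.

Applying (c) to the constant term and using descent of orbital integrals, we get

(d) If $\phi$ is killed by all characters induced from $\tM$, then $\TO_x(\phi)=0$ for all $x \in \tM$ which are strongly regular in $\tG$.

\subsection{}\label{elliptic} We need the theory of twisted elliptic characters \cite[\S\S 2.8--2.12 and 7.3]{Wa}, which extends \cite{Ar93}. The span of the tempered characters of $\tM$ is
\[\tag{a} \bigoplus_{\tM'} \Ind_{\tM'}^{\tM}\bigl(D_{ell}(\tM')^{W(\tM')}\bigr).\]
Here $\tM'$ runs over the conjugacy classes of Levi subspaces of $\tM$, and $W(\tM')$ is the normalizer of $\tM'$ in $M(E)$ modulo $M'(E)$. The spaces $D_{ell}$ have the following properties.

(b) A nonzero element of $D_{ell}(\tM)$ does not vanish on the elliptic set.

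(c) The space $D_{ell}(\tM)$ is spanned by twisted characters of representations induced from discrete series $\tau$ of Levi subgroups $M_1$ of $M$, subject to two conditions. First, no rank one Plancherel measure vanishes at $\tau$. Second, some $\tw \in \tM$ normalizes $(M_1, \tau)$ and has no nonzero fixed vector in $\fa_{M_1}/\fa_M$.

As usual, $\fa_M$ is the real cocharacter space of the maximal $E$-split central torus of $M$.

\subsection{}\label{transfer} Let $\Theta$ be a stable tempered virtual character of $G^*(F)$. We view it as a function on the strongly regular part of $\fc_G(F)$. We use the following results.

(a) Every $\phi \in C_c^\infty(\tG)$ is associated to some $f^* \in C_c^\infty(G^*(F))$.

(b) The function $\Theta \circ \cN_G$ is a virtual character of $\tG$, and $(\Theta \circ \cN_G)(\phi)=\Theta(f^*)$.

(c) If $\Theta(f^*)=0$ for all such $\Theta$, then $\SO_y(f^*)=0$ for all strongly regular $y$.

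For (a) see \cite{La99}. For (b) and (c) see \cite{Ar96} and \cite[Chapter XI]{MW}, applied to the principal endoscopic datum, whose group is $G^*$ and whose transfer factor is $1$. It follows that

(d) $\phi \in C_c^\infty(\tG)$ and $f \in C_c^\infty(G(F))$ are associated if and only if $(\Theta \circ \cN_G)(\phi)=(\Theta \circ c_G)(f)$ for all such $\Theta$.

Finally, Hansen \cite[Theorem 1.1]{Han} proved that the elements of the Bernstein center constructed by Fargues and Scholze \cite{FS} preserve the space of functions with vanishing stable orbital integrals. We use this in the following form.

\begin{lem}\label{separate}
Every stable tempered virtual character of $G^*(F)$ is a sum of stable tempered virtual characters, in each of which all Iwahori-spherical constituents have the same Satake parameter.
\end{lem}

\begin{proof}
The elements just mentioned separate Fargues-Scholze parameters. By Hansen's theorem, the sum of the terms with a given Fargues-Scholze parameter is therefore stable.

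These parameters are compatible with parabolic induction and with class field theory \cite[Theorem I.9.6]{FS}. So the parameter of an Iwahori-spherical $\pi$ is given by a cocycle which is trivial on $\Gamma_0$ and sends Frobenius to an element of $\hat T^{\Gamma_0}$ representing $s(\pi)$. An element of $\hat G$ conjugating one such cocycle to another lies in $\hat G^{\Gamma_0}$. By \cite[Theorem 1.1]{Ha15}, the two Satake parameters are then equal.
\end{proof}

Most of the paper is devoted to the next theorem.

\begin{thm}\label{main'}
Let $\Theta$ be a stable tempered virtual character of $G^*(F)$ and let $\pi$ be an Iwahori-spherical constituent of $\Theta \circ \cN_G$. Then $\Theta$ has an Iwahori-spherical constituent $\pi^*$ with $s(\pi)=s(\pi^*) \circ \Nm$.
\end{thm}

\section{The unit element and the vanishing theorem}

\subsection{} The following lemma is Kottwitz's argument \cite{Ko86a}, put in a form which also applies to cosets. We will need that form in section 5.

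\begin{lem}\label{lang}
Let $H$ be a connected reductive group over $L$ and let $\cK$ be a parahoric subgroup of $H(L)$. Let $A$ and $B$ be commuting automorphisms of $H$ which preserve $\cK$ and are semilinear over $\s$ and $\s^r$ respectively. Set $\gamma=A^r B^{-1}$. Let $c$ be a morphism from $H$ to an affine $L$-variety with $c(h k \gamma(h)^{-1})=c(k)$. Then the image of $e_{\cK^B}$ under $k \mapsto c(k A(k) \cdots A^{r-1}(k))$ equals the image of $e_{\cK^A}$ under $c$.
\end{lem}

\begin{proof}
Embed the target in an affine space and let $\Phi$ be the pullback to $\cK$ of the characteristic function of a ball. As $\cK$ is bounded, $\Phi$ factors through a congruence quotient $\Gamma$ of $\cK$. This is a connected algebraic group over the residue field of $L$. By Lang's theorem, $\cK^A \to \Gamma^A$ and $\cK^B \to \Gamma^B$ are surjective.

We form $\Gamma \rtimes \ZZ^2$, where $\ZZ^2$ has basis $A, B$, and regard $\Phi$ as a $\Gamma$-invariant function on the coset $\Gamma\gamma$. Consider
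\[\tag{a} \sum_{(A', B')} \frac{\Phi(A'^r B'^{-1})}{\# \mathrm{Stab}_\Gamma(A', B')},\]
the sum over the $\Gamma$-conjugacy classes of commuting pairs in $\Gamma A \times \Gamma B$.

By Lang's theorem for $B$, each class contains a pair $(k A, B)$ with $k \in \Gamma^B$, unique up to $\Gamma^B$-conjugacy. So (a) is the average of $\Phi(k A(k) \cdots A^{r-1}(k) \gamma)$ over $\Gamma^B$. By Lang's theorem for $A$, each class contains a pair $(A, (k\gamma)^{-1} A^r)$ with $k \in \Gamma^A$, unique up to $\Gamma^A$-conjugacy. So (a) is also the average of $\Phi(k\gamma)$ over $\Gamma^A$.
\end{proof}

Taking $H=G$, $A=\s$, $B=\s^r$ and $c=c_G$, we obtain

\begin{cor}\label{unit}
The image of $e_{K_E}\theta$ under $\cN_G$ equals the image of $e_K$ under $c_G$.
\end{cor}

\subsection{Proof of Theorem \ref{main} (2)} As in the known cases \cite{Sh}, \cite{CH}, we test $\phi=z e_{K_E}$ against induced characters. Let $Y=c_G(G(F))$. It is closed in $\fc_G(F)$, since it is the union of the images of finitely many maximal tori under finite morphisms. We have to show that $\TO_x(\phi)=0$ if $\cN_G(x) \notin Y$.

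First let $x$ be strongly regular and set $y=\cN_G(x)$. A generic $F$-rational cocharacter of the centralizer $T_y$ of $x$ defines a twisted pair $(P, M)$ with $x \in \tM$, and $T_y$ is an elliptic maximal torus of $M^*$. Elliptic maximal tori transfer to all inner forms \cite[\S 10]{Ko86b}. If $G$ had an $F$-parabolic subgroup of the same type as $P$, then $y$ would come from its Levi factor. As $y \notin Y$, there is no such parabolic subgroup.

We claim that no element $k\theta$ of $K_E\theta$ normalizes a conjugate $P'$ of $P$. By Lang's theorem, $k\s=h \s h^{-1}$ for some $h \in G(L)$. If $k\theta$ normalized $P'$, then $h^{-1} P' h$ would be $\s$-stable and hence defined over $F$. The claim is proved.

By \S\ref{facts} (b), every character induced from $\tM$ kills $e_{K_E}$. Since $z$ acts by a scalar on a representation induced from an irreducible one, these characters also kill $\phi$. By \S\ref{facts} (d), $\TO_x(\phi)=0$.

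For general $x$, choose a compact open neighborhood $\mathcal U$ of $\cN_G(x)$ disjoint from $Y$. The restriction of $\phi$ to $\cN_G^{-1}(\mathcal U)$ is killed by all strongly regular orbital integrals. By \S\ref{facts} (c), it is killed by $\TO_x$. \qed

\section{Reduction to cuspidal characters}

\subsection{} We first show that Theorem \ref{main'} implies Theorem \ref{main} (1).

Write $\phi=z e_{K_E}$. We check the criterion \S\ref{transfer} (d). By Lemma \ref{separate}, we may assume that the Iwahori-spherical constituents of $\Theta$, if any, all have the same parameter $s$. By Theorem \ref{main'}, the Iwahori-spherical constituents of $\Theta \circ \cN_G$ have parameter $s \circ \Nm$. By the same theorem for $r=1$, those of $\Theta \circ c_G$ have parameter $s$. Hence by Corollary \ref{unit},
\begin{align*}
(\Theta \circ \cN_G)(\phi) &=z(s \circ \Nm)\, (\Theta \circ \cN_G)(e_{K_E}) \\
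&=\Nm(z)(s)\, (\Theta \circ c_G)(e_K)=(\Theta \circ c_G)(b(\phi)).
\end{align*}

\begin{rem}
The same computation shows more. If $\phi$ on $G(E)$ and $f$ on $G(F)$ are any two associated functions which are bi-invariant under Iwahori subgroups, then $z\phi$ and $\Nm(z) f$ are associated.
\end{rem}

\subsection{} We now begin the proof of Theorem \ref{main'}.

\begin{lem}\label{jacquet}
Let $(P, M)$ be a twisted pair. Then $r_{P^*}\Theta$ is stable and $r_P(\Theta \circ \cN_G)=(r_{P^*}\Theta) \circ \cN_M$.
\end{lem}

\begin{proof}
Let $x \in \tM$ be strongly regular for $M$, and let $\gamma \in M^*(F)$ satisfy $c_M(\gamma)=\cN_M(x)$. Choose a central element $a$ of $M^*(F)$ which strictly contracts the unipotent radical of $P^*$. It is also a central element of $M(E)$ commuting with $\tM$, and $\cN_M(a^k x)=c_M(a^{kr}\gamma)$. Comparing $r$-th powers, we see that $\delta_P(a^k x)=\delta_{P^*}(a^{kr}\gamma)$. Thus \S\ref{facts} (a) gives
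$$r_P(\Theta \circ \cN_G)(a^k x)=(r_{P^*}\Theta)(a^{kr}\gamma) \quad \text{ for } k \gg 0.$$
Both sides are linear combinations of exponential functions of $k$. So they agree for $k=0$. The case $G=G^*$, $r=1$ of this equality says that $r_{P^*}\Theta$ is stable.
\end{proof}

We call a virtual character of $\tM$ {\it cuspidal} if its Jacquet modules along all proper twisted pairs of $\tM$ are zero. Its constituents need not be supercuspidal. The next two propositions will be proved in sections 4--6.

\begin{prop}\label{isotropic}
Let $\Xi$ be a stable virtual character of $\tM$. Suppose that $\Xi$ has a nonzero cuspidal component $\Psi$ with Iwahori-spherical constituents. Then $M$ is anisotropic over $E$ modulo its center.
\end{prop}

\begin{prop}\label{anisotropic}
Suppose that $M_{der}$ is simply connected and anisotropic over $E$. Let $D=M^*/M^*_{der}$ and write $\det$ for the maps $M^* \to D$ and $M \to D_E$. Let $\Xi^*$ be a stable virtual character of $M^*(F)$ such that $\Xi^* \circ \cN_M$ is a virtual character of $\tM$, and let $\chi$ be a weakly unramified character which is a constituent of the latter. Then there is a character $\eta$ of $D(F)$ such that $\chi=\eta \circ \Nm \circ \det$ and $\eta \circ \det$ has the cuspidal support of a constituent of $\Xi^*$.
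\end{prop}

\subsection{Proof of Theorem \ref{main'}} Choose a $z$-extension of $G$. It is surjective on $F$-points and on $E$-points, and also on the kernels of the Kottwitz maps of Levi subgroups. The same holds for the corresponding extension of $G^*$. So a representation is Iwahori-spherical if and only if its pullback is, and its Satake parameter is determined by that of its pullback. Pulling back $\Theta$ and $\pi$, we may assume that $G_{der}$ is simply connected.

Let $\Upsilon$ be the component of $\Theta \circ \cN_G$ containing $\pi$. Among the twisted pairs with $r_P \Upsilon \neq 0$, choose $(P, M)$ with $\dim M$ minimal. Let $\Psi$ be a nonzero component of $r_P \Upsilon$. By transitivity of Jacquet modules, $\Psi$ is cuspidal. A cuspidal support for $M$ determines one for $G$, so $\Psi$ is also a component of $r_P(\Theta \circ \cN_G)$. This character is stable by Lemma \ref{jacquet}.

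By Proposition \ref{isotropic}, $M$ is a minimal Levi subgroup over $E$. So the only constituent of $\Psi$ is a weakly unramified character $\chi$, and $(M, \chi)$ is the cuspidal support of $\pi$. Let $\eta$ be given by Proposition \ref{anisotropic} for $\Xi^*=r_{P^*}\Theta$. Then $\Theta$ has a constituent $\pi^*$ with cuspidal support $(T^*, \xi)$, where
$$\xi=(\eta \circ \det)\, \delta_{B^* \cap M^*}^{-1/2}.$$

Since $M_{der}$ is simply connected, $\det: M(E) \to D(E)$ is surjective and the Kottwitz map of $M$ is the pullback of that of $D$. So $\eta \circ \Nm$ is trivial on the parahoric subgroup of $D(E)$. As $E/F$ is unramified, the norm maps this subgroup onto the parahoric subgroup of $D(F)$. Hence $\eta$ and $\xi$ are weakly unramified, and $\pi^*$ is Iwahori-spherical. The modulus character over $E$ is the composite of the one over $F$ with the norm. Therefore $s(\pi)=\xi \circ \Nm=s(\pi^*) \circ \Nm$. \qed

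\section{Reduction to the superbasic case}

\subsection{} In this section, $\Psi$ is a nonzero cuspidal virtual character of $\tM$ whose constituents all have cuspidal support $(M_0, \chi)$. Here $M_0$ is a minimal Levi subgroup of $M$ over $E$ and $\chi$ is weakly unramified.

\begin{lem}\label{unitary}
The character $|\chi|$ extends to a positive character of $M(E)$.
\end{lem}

\begin{proof}
Fix a minimal parabolic subgroup of $M$ with Levi factor $M_0$, and an element $x \in \tM$ normalizing both. By the Langlands classification, an irreducible representation $\pi$ of $M(E)$ is the unique irreducible subrepresentation of $\Ind_Q^M \tau$ for a unique standard $Q$ and a unique essentially tempered $\tau$ with strictly negative exponent. Let $\nu(\pi)$ be the length of this exponent, taken modulo the center of $M$. The geometric lemma gives the following (see \cite[\S 5]{BDK} and \cite[XI.2]{BW}).

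(a) The representation $\tau$ occurs exactly once in $r_Q \pi$. It does not occur in $r_Q \pi'$ if $\pi' \not\cong \pi$ is irreducible and $\nu(\pi') \le \nu(\pi)$.

Choose a constituent $\pi$ of $\Psi$ with $\nu(\pi)$ maximal. By uniqueness, $x$ fixes $(Q, \tau)$. By (a), $\tau$ is a constituent of $r_Q \Psi$. Since $\Psi$ is cuspidal, $Q=M$. So all constituents of $\Psi$ are essentially tempered.

Let $\pi \mapsto \hat\pi$ be the Aubert involution on irreducible representations. It commutes with automorphisms, and the composition factors of $r_Q \hat\pi$ are the duals of those of $r_{\bar Q} \pi$, where $\bar Q$ is opposite to $Q$ (see \cite{Au}). Choose a constituent $\pi$ of $\Psi$ with $\nu(\hat\pi)$ maximal, and let $(Q, \tau)$ be the data of $\hat\pi$. By (a), $\hat\tau$ is a constituent of $r_{\bar Q} \Psi$. Again $Q=M$.

Thus both $\pi$ and $\hat\pi$ are essentially tempered. By Casselman's criterion, the real part of an exponent of $\pi$ along $M_0$ lies, modulo the center, both in the cone spanned by the positive roots and in its negative. So it is central.
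\end{proof}

This extension of $|\chi|$ is fixed by $\tM$, so we may twist $\Psi$ by its inverse. In the rest of this section we assume that $\chi$ is unitary. Then $\Psi$ is tempered.

\begin{lem}\label{nonzero}
The projection of $\Psi$ to $D_{ell}(\tM)$ is nonzero. In particular, $\Psi$ does not vanish on the elliptic set.
\end{lem}

\begin{proof}
Write $\Psi=\sum \Ind \Psi_{\tM'}$ as in \S\ref{elliptic} (a). Choose $\tM'$ of maximal dimension with $\Psi_{\tM'} \neq 0$, and suppose that $\tM' \neq \tM$. Let $x$ be elliptic in $\tM'$, and take $a$ as in \S\ref{facts} (a) for a twisted pair with Levi subspace $\tM'$.

For $k \gg 0$, the element $a^k x$ is strongly regular in $\tM$, and every Levi subspace containing it contains $\tM'$. By \S\ref{facts} (b) and the choice of $\tM'$, $\Psi(a^k x)$ is a positive multiple of $\Psi_{\tM'}(a^k x)$. On the other hand, $\Psi(a^k x)=0$ by \S\ref{facts} (a). As $\Psi_{\tM'}(a^k x)$ is a linear combination of exponential functions of $k$, we get $\Psi_{\tM'}(x)=0$. This contradicts \S\ref{elliptic} (b).

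The last assertion follows from \S\ref{facts} (b) and \S\ref{elliptic} (b).
\end{proof}

\subsection{}\label{factor} Suppose now that $M \neq M_0$. Let $H=H_1 \times \cdots \times H_m$ be the product of an $\tM$-orbit of isotropic $E$-simple factors of the simply connected cover $M_{sc}$ of $M_{der}$. The affine Weyl group of $H$ over $E$ is $Q^\vee \rtimes W$, where $Q^\vee$ is the coroot lattice of a reduced root system $\Sigma$. The pullback of $\chi$ to the minimal Levi subgroup of $H(E)$ is a unitary character of $Q^\vee$.

\begin{lem}\label{superbasic}
There is an integer $n \ge 2$ with the following properties.

(1) The Iwahori-Hecke algebra of each $H_j(E)$ is of type $\tilde A_{n-1}$ with equal parameters.

(2) Some $W$-conjugate of $\chi$ sends every simple coroot to $e^{2\pi i/n}$.

(3) If $x \in \tM$ preserves the apartment of $H$, then the linear part of $x^m$ lies in $W$.
\end{lem}

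\begin{proof}
A discrete series whose cuspidal support is a unitary character of $M_0(E)$ must be a representation of $M_0(E)$ itself. So by Lemma \ref{nonzero}, the pair $(M_0, \chi)$ satisfies the conditions of \S\ref{elliptic} (c), for some $\tw \in \tM$.

By Macdonald's formula \cite[\S 3]{Ca80}, the Plancherel measure attached to $\alpha \in \Sigma$ vanishes at $\chi$ if $\chi(\alpha^\vee)=1$. It also vanishes if $\chi(\alpha^\vee)=-1$ and the affine roots $\alpha$ and $\alpha+1$ have different parameters. So neither case occurs.

Write $\chi=e^{2\pi i \langle v, \cdot\rangle}$ with $v \in V=\mathrm{Hom}(Q^\vee, \mathbb R)$. The hyperplanes $\langle \cdot, \alpha^\vee\rangle \in \ZZ$ cut $V$ into alcoves, and $v$ lies in an open alcove $C=C_1 \times \cdots \times C_m$. Since $\tw$ fixes $\chi$, the vector $\lambda=v-\tw(v)$ is integral on $Q^\vee$. So the affine map $\epsilon: u \mapsto \tw(u)+\lambda$ permutes the alcoves. It fixes $v$, and hence preserves $C$.

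As $\tw$ has no nonzero fixed vector, $\epsilon^m$ has a unique fixed point in the closure of the simplex $C_j$, and this point is interior. The barycenter of any orbit of vertices is fixed. Hence $\epsilon^m$ is transitive on the vertices of $C_j$, and $v$ is the barycenter of $C$. In other words, $\epsilon$ is superbasic in the sense of \cite[\S 3.1]{HN}.

An automorphism of a connected affine Dynkin diagram is transitive only if the diagram is $\tilde A_{n-1}$ and the automorphism is a rotation. So each component of $\Sigma$ has type $A_{n-1}$, (2) holds, and the linear part of $\tw^m$ lies in $W$. This gives (3), as the linear parts of $x$ and $\tw$ differ by an element of $W$. The parameters are automatically equal if $n \ge 3$. If $n=2$, they are equal because $\chi(\alpha^\vee)=-1$.
\end{proof}

\section{The superbasic case}

\subsection{}\label{5.1} In this section we prove Proposition \ref{isotropic}. We assume that $M \neq M_0$ and derive a contradiction. Write $M_{sc}=H \times H'$ with $H$ as in \S\ref{factor}.

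Fix an alcove $\mathbf a$ in the apartment of $H$ over $E$. For a vertex $v$ of $\mathbf a$, let $K_v$ be its stabilizer in $H(E)$. All these vertices are special. By Lemma \ref{superbasic}, the Iwahori-Hecke algebra of $H_j(E)$ is that of $SL_n$ over some $p$-adic field. Moreover, $\chi$ corresponds to the unitary unramified principal series of $SL_n$ which has $n$ summands, permuted simply transitively by the rotations of the alcove. Therefore the principal series of $H(E)$ attached to $\chi$ is
$$\bigoplus_v \pi_v,$$
where $\pi_v$ is irreducible, $\dim \pi_v^{K_v}=1$ and $\pi_v^{K_{v'}}=0$ for $v' \neq v$.

The group $M(E)$ permutes the $\pi_v$. Let $\Xi_1$ be the sum of the terms of $\Xi$ whose restriction to $H(E)$ is a direct sum of representations $\pi_v$. Then $\Psi$ is a component of $\Xi_1$. We will show that

(a) $\Xi_1$ vanishes on the elliptic set of $\tM$.

This gives the desired contradiction. Indeed, choose $z$ in the Bernstein center of $M(E)$ with $z \Xi_1=\Psi$, and let $f \in C_c^\infty(\tM)$ be supported on the elliptic set. All properly induced characters kill $f$, and hence kill $z f$. By \S\ref{facts} (d), the strongly regular orbital integrals of $z f$ vanish off the elliptic set. By (a) and the Weyl integration formula, $\Psi(f)=\Xi_1(z f)=0$. This contradicts Lemma \ref{nonzero}.

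\subsection{}\label{5.2} Each $H(E)$-coset in $\tM$ contains an element $x$ which preserves $\mathbf a$ and the apartment of $H$. Fix such an $x$. We pull back virtual characters of $\tM$ to the twisted space $H(E)x \times H'(E)x$ along $(h x, h' x) \mapsto h h' x$. The results are virtual characters, since irreducible representations of $M(E)$ have finite length over $M_{sc}(E)$. It suffices to prove \S\ref{5.1} (a) after each such pullback.

The representation $\pi_v$ is fixed by $x$ if and only if $x(v)=v$. If $x$ fixes no vertex, then the pullback of $\Xi_1$ is zero. So we assume that $x$ fixes a vertex. By Lemma \ref{superbasic} (3), $x^m$ acts on each factor of $\mathbf a$ by a rotation. Hence $x^m$ acts trivially on the apartment, and $x$ fixes exactly $n$ vertices $v_0, \dots, v_{n-1}$. Write $K_i=K_{v_i}$. Let $\tpi_i$ be the extension of $\pi_{v_i}$ for which $x$ acts trivially on the $K_i$-fixed line.

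The Weyl chamber at $v_0$ containing $\mathbf a$ defines an $x$-stable minimal parabolic subgroup of $H$. By Lemma \ref{superbasic} (2), we may realize the principal series by inducing an $x$-invariant character from it. Then $x$ acts on this space of functions by transport of structure. By the Iwasawa decomposition, it acts trivially on each $K_i$-fixed line. Hence

(a) $\tpi_0+\cdots+\tpi_{n-1}$ is induced from a proper Levi subspace of $H(E)x$.

The pullback of $\Xi_1$ has the form $\sum_i \tpi_i \otimes \Xi'_i$, where the $\Xi'_i$ are virtual characters of $H'(E)x$. No $\tpi_i$ occurs in the pullback of $\Xi-\Xi_1$. By (a) and \S\ref{facts} (b), it remains to prove that
\[\tag{b} \Xi'_0=\Xi'_1=\cdots=\Xi'_{n-1}.\]
This is where the stability of $\Xi$ is used.

\subsection{} The factor of $M^*_{sc}$ corresponding to $H$ is $F$-simple. So it has the form $H^*=\Res_{F'/F} S^*$ with $S^*$ absolutely simple and quasi-split. We have $E \otimes_F F'=(E')^m$ with $E'/F'$ unramified, and $H_1=\Res_{E'/E} S_1$ for an inner form $S_1$ of $S^*_{E'}$.

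By Lemma \ref{superbasic} (1) and the tables in \cite[\S 4]{Ti}, $S_1$ is $SL_n(\Delta)$ for a division algebra $\Delta$, or the non quasi-split unramified $SU_4$, or a ramified $SU_3$. In the last two cases $n=2$.

Suppose that $S_1=SL_n(\Delta)$ and that $S^*$ is not split. Then $S^*$ is an unramified $SU_N$ with $N \ge 3$, and $x^m$ acts on the Dynkin diagram of $S_1$ by the nontrivial automorphism. By Lemma \ref{superbasic} (3), $n=2$. Moreover, $\Delta$ has the same invariant as its opposite, so $N=4$.

Thus we are in one of the following cases.

Case (I): $S^*=SL_N$.

Case (II): $n=2$ and $S^*$ is the unramified $SU_4$.

Case (III): $n=2$ and $S^*$ is a ramified $SU_3$.

\subsection{} We prove \S\ref{5.2} (b) in Case (I). Let $Z$ be the center of $H^*$. It is the group of $x$-fixed points in the center of $\mathbf H=\Res_{E/F} H$. So $\mathbf H/Z$ acts by conjugation on the twisted space $\mathbf H x$. Since $H^1(F, \mathbf H)=1$, the map
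$$(\mathbf H/Z)(F) \to H^1(F, Z)=F'^\times/(F'^\times)^N$$
is surjective. Choose $g$ over the class of a uniformizer. Its image in $H_{ad}(E)=PGL_n(\Delta)^m$ has in each factor a reduced norm of valuation $\pm 1$ modulo $N$.

After multiplying $g$ by an element of $H(E)$, we may assume that it preserves $\mathbf a$. It then rotates each factor of $\mathbf a$ by one step. The element $g x g^{-1} x^{-1}$ of $H(E)$ preserves $\mathbf a$, so it lies in the Iwahori subgroup. Hence $g$ permutes the vertices $v_i$ cyclically, and also the normalized characters $\tpi_i$. On the other hand, $g$ preserves $\cN_M$ and so fixes the pullback of $\Xi$. This proves \S\ref{5.2} (b).

\subsection{}\label{5.5} Now let $n=2$. A simple module $\mathcal V$ for the Hecke algebra of type $\tilde A_1$ has dimension at most two. If the dimension is two, then the invariants of each of the two maximal parahoric subgroups form a line. So the dimensions of the two spaces of invariants differ only for the two characters other than the trivial and the Steinberg character. For equal parameters, these are the two summands of the principal series in \S\ref{5.1}.

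If an irreducible Iwahori-spherical representation of $H(E)$ is fixed by $x$, then its Hecke module is $\mathcal V^{\otimes m}$, and $x$ acts by a multiple of the cyclic permutation. It follows that
$$f=(e_{K_0}-e_{K_1})x$$
has trace $1$ on $\tpi_0$, trace $-1$ on $\tpi_1$ and trace $0$ on the extensions of all other irreducible representations. So for any test function $f'$ on $H'(E)x$, the pullback of $\Xi$ takes the value $\Xi'_0(f')-\Xi'_1(f')$ on $f \otimes f'$.

Since $\Xi$ is locally integrable and factors through $\cN_M$, \S\ref{5.2} (b) follows from the next lemma and Fubini's theorem.

\begin{lem}\label{rankone}
In Cases (II) and (III), for any $h' \in H'(E)$, the measures $e_{K_0} h' x$ and $e_{K_1} h' x$ have the same image under $\cN_M$.
\end{lem}

\begin{proof}
Write $h' x=\delta\theta$. The elements $A=\delta\s$ and $B=\s^r$ act on $H(L)$ and commute, and $\gamma=A^r B^{-1}$ is the element $N\delta$ of $M(E)$. Let $\cK_i$ be the stabilizer of $v_i$ in $H(L)$. By Lemma \ref{lang}, the image of $e_{K_i} h' x$ under $\cN_M$ is the image of $e_{\cK_i^A}$ under $k \mapsto c_M(k\gamma)$.

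As $A$ fixes a point of the building, it is the Frobenius automorphism of an inner form $\Res_{F'/F} S$ of $H^*$. Here $S$ is the special unitary group of a hermitian space. The element $\gamma$ commutes with $A$, so it acts through an element of $S_{ad}(F')$. We lift this element to $g \in S^+(F')$, where $S^+$ is the group of unitary similitudes in Case (II) and the unitary group in Case (III). This is possible by Hilbert's Theorem 90, and because in odd dimension a similitude is a scalar multiple of an isometry.

For $k \in S(F')$, the point $c_M(k\gamma)$ depends only on $c_{S^+}(k g)$. Let $L'$ and $\s'$ be the analogues of $L$ and $\s$ for $F'$. Then $S(L')$ is one factor of $H(L)$, and from now on $\cK_i$ denotes the corresponding factor of the group above. It suffices to show that

(a) the measures $e_{\cK_0^{\s'}}\, g$ and $e_{\cK_1^{\s'}}\, g$ have the same image under $c_{S^+}$.

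The groups $\cK_0$ and $\cK_1$ contain a common Iwahori subgroup, which is normalized by $\s'$ and $g$. Since $\langle A, B\rangle=\langle A, \gamma\rangle$, their types are the two orbits of $\langle \s', g\rangle$ on the affine Dynkin diagram of $S$ over $L'$.

\

Case (II). The diagram is a square. On it, $\s'$ acts by a reflection and $g$ by a rotation commuting with $\s'$. If $\s'$ fixes no node, then $g$ acts trivially, and we let $\rho$ be the rotation by two steps. If $\s'$ fixes a node, then $g$ is the rotation by two steps, and we let $\rho$ be a rotation by one step. In both cases $\rho$ exchanges the two orbits, and $\rho \s' \rho^{-1}=\rho^2 \s'=g^{-1}\s'$ on the diagram.

Set $\s''=\Ad(g)^{-1}\s'$. We lift $\rho$ to an element of $S_{ad}(L')$ normalizing the Iwahori subgroup. By Lang's theorem for the Iwahori subgroup of $S_{ad}(L')$, we can choose the lift so that $\rho \s' \rho^{-1}=\s''$. The commutator $\rho g \rho^{-1} g^{-1} \in S(L')$ preserves the alcove, so it lies in $\cK_1$. Thus conjugation by $\rho$ carries $\cK_0 g$ onto $\cK_1 g$, and carries $e_{\cK_0^{\s'}}\, g$ to $e_{\cK_1^{\s''}}\, g$. It also preserves $c_{S^+}$.

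Finally, we apply Lemma \ref{lang} over $F'$ to the pair $(\s', \s'')$, with $r=1$. It shows that $e_{\cK_1^{\s''}}\, g$ and $e_{\cK_1^{\s'}}\, g$ have the same image. This proves (a).

\

Case (III). Let $K_0^+$ and $K_1^+$ be the stabilizers of the two vertices in $S^+(F')=U_3(F')$. The Hecke algebra of $U_3(F')$ with respect to $K_0^+ \cap K_1^+$ is the Iwahori-Hecke algebra of $SU_3(F')$. As in \S\ref{5.5}, the function $e_{K_0^+}-e_{K_1^+}$ has traces $1$ and $-1$ on the two summands $\pi^+$ and $\pi^-$ of a unitary principal series, and trace $0$ on all other irreducible representations.

The representations $\pi^\pm$ form an $L$-packet, and $\pi^+-\pi^-$ is a multiple of an endoscopic transfer from $U_2 \times U_1$. See \cite[\S\S 12.2 and 13.1]{Ro90} or \cite[Theorem 3.2.1]{Mok}. So $\pi^+-\pi^-$ is orthogonal to all stable characters on the elliptic set. By the orthogonality relations \cite{Ar93}, $\pi^+$ and $\pi^-$ have the same coefficient in every stable tempered virtual character. By \S\ref{transfer} (c) and the Weyl integration formula, $e_{K_0^+}$ and $e_{K_1^+}$ have the same image under $c_{S^+}$.

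For $u \in U_1(F')$, let $d(u)=\mathrm{diag}(1, u, 1) \in K_0^+ \cap K_1^+$. Then $e_{K_i^+}$ is the average over $u$ of the measures $e_{\cK_i^{\s'}}\, d(u)$. The image of $e_{\cK_i^{\s'}}\, d(u)$ is supported on the classes of determinant $u$ and is weakly continuous in $u$. So the images for $i=0, 1$ agree for each $u$. Taking $u=\det(g)$, we get (a).
\end{proof}

The proof of Proposition \ref{isotropic} is complete.

\section{The anisotropic case}

\subsection{} In this section we prove Proposition \ref{anisotropic}. Set $S=M^*_{der}$ and $\mathbf S=\Res_{E/F} M_{der}$. Both groups are simply connected, so they have trivial $H^1$ over $F$. The group $\mathbf S(F)=M_{der}(E)$ is compact. For $u \in D(F)$, let $M^*_u$ and $\fc_u$ be the fibers of $M^*$ and $\fc_M$ over $u$. For strongly regular $y \in \fc_u(F)$, set $S_y=T_y \cap S$. We call $y$ elliptic if $S_y$ is anisotropic.

Let $x \in \tM$ and $u=\det(x^r)$. We compare the two maps
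$$\cN_M: \mathbf S x \to \fc_u, \qquad c_M: M^*_u \to \fc_u.$$
Over $\bar F$, the $\mathbf S$-space $\mathbf S x$ is induced from the $S$-space $M^*_u$ along the diagonal $S \to S^r \cong \mathbf S$, compatibly with invariant volume forms. Hence the Weyl integration formulas for $\mathbf S(F)$ acting on $\mathbf S(F)x$ and for $S(F)$ acting on $M^*_u(F)$ involve the same measure $dy$ on $\fc_u(F)$.

\begin{lem}\label{fibers}
Let $y \in \fc_u(F)$ be strongly regular. If $y$ is not elliptic, then no element of $\mathbf S(F)x$ lies over $y$. If $y$ is elliptic, then the number of orbits over $y$ is $\# H^1(F, S_y)$, both in $\mathbf S(F)x$ and in $M^*_u(F)$.
\end{lem}

\begin{proof}
The two fibers are homogeneous spaces under $\mathbf S$ and $S$, with stabilizer $S_y$. If the first has a rational point, then $S_y$ embeds in the anisotropic group $\mathbf S$. Conversely, let $S_y$ be anisotropic. Then $H^2(F, S_y)=0$ by Tate-Nakayama duality. So each fiber is dominated by a torsor (see \cite{Bo}), and this torsor is trivial. Thus the fiber has a rational point, and its rational orbits are parametrized by $H^1(F, S_y)$.
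\end{proof}

\subsection{} For a virtual character $\Pi$ of $M^*(F)$, set
$$e_\Pi(u)=\int_{y \in \fc_u(F) \text{ elliptic}} \vol(S_y(F))^{-1} \sum_\gamma \Pi(\gamma)\, dy,$$
where $\gamma$ runs over the $S(F)$-conjugacy classes above $y$. Since $\Xi^*$ is stable, Lemma \ref{fibers} gives
\[\tag{a} \int_{M_{der}(E)} (\Xi^* \circ \cN_M)(h x)\, dh=e_{\Xi^*}(\det(x^r)),\]
where $dh$ has total mass one.

Let $\Pi$ be irreducible and let $Z_0$ be the maximal split central torus of $M^*$. The function $e_\Pi$ transforms under $Z_0(F)$ by the central character of $\Pi$, and $D(F)/\det Z_0(F)$ is compact. So $e_\Pi$ has a Fourier expansion in those characters $\eta$ of $D(F)$ for which $\Pi_\eta=\Pi \otimes (\eta \circ \det)^{-1}$ is trivial on $Z_0(F)$.

An $M^*(F)$-conjugacy class over $y$ splits into $[D(F): \det T_y(F)]$ classes under $S(F)$. For compatible measures, this index divided by $\vol(S_y(F))$ is a constant multiple of $\vol(T_y(F)/Z_0(F))^{-1}$. Hence the coefficient of $\eta$ is a constant multiple of the integral of $\Pi_\eta$ over the elliptic conjugacy classes of $(M^*/Z_0)(F)$. By \cite[\S 2]{Ko88}, this integral is the Euler characteristic of the cohomology of $(M^*/Z_0)(F)$ with coefficients in $\Pi_\eta$. It vanishes unless $\Pi_\eta$ has the cuspidal support of the trivial representation \cite[X.4]{BW}.

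\subsection{Proof of Proposition \ref{anisotropic}} We have shown that the right-hand side of (a) is, almost everywhere, a finite linear combination of functions $x \mapsto \eta(\det(x^r))$, where $\eta \circ \det$ has the cuspidal support of a constituent of $\Xi^*$. Each of these functions is a twisted character extending $\eta \circ \Nm \circ \det$.

The left-hand side of (a) is the sum of the terms of $\Xi^* \circ \cN_M$ which are trivial on $M_{der}(E)$. So it has $\chi$ as a constituent. By linear independence of characters, $\chi=\eta \circ \Nm \circ \det$ for one of these $\eta$. \qed

\

This finishes the proofs of Theorem \ref{main'} and Theorem \ref{main}.

\appendix

\section{The acceptable elements which contribute}

\subsection{} Let $\{\mu\}$ be a conjugacy class of geometric cocharacters of $G$, defined over $E$. Let $\phi \in \cZ(G(E), K_E)$ be supported on the double cosets indexed by $\Adm(\{\mu\})$, as is the test function of \cite{HR}. If $\TO_{\delta\theta}(\phi) \neq 0$, then the $\s$-conjugacy class of $\delta$ lies in the set $B(G, \{\mu\})$ of acceptable elements. By \cite{He}, every acceptable element meets the admissible double cosets. However, when $G$ is not quasi-split, many acceptable elements contribute nothing.

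\begin{cor}
Let $\phi \in \cZ(G(E), K_E)$ and let $\delta \in G(E)$ have semisimple norm. If $\TO_{\delta\theta}(\phi) \neq 0$, then the Newton point of $\delta$ is conjugate to a fractional cocharacter of $G$ defined over $F$.
\end{cor}

\begin{proof}
By Theorem \ref{main} (2), $N\delta$ is conjugate to some $\gamma \in T(F)$, where $T$ is a maximal $F$-torus of $G$. In any representation of $G$, the slopes of $\delta\s$ are the valuations of the eigenvalues of $N\delta$, divided by $r$. So the Newton point is conjugate to the element $\alpha \mapsto \frac{1}{r}\mathrm{val}(\alpha(\gamma))$ of $X_*(T) \otimes \QQ$. This element is Galois invariant.
\end{proof}

\begin{example}
Let $G$ be the adjoint group of a central division algebra over $F$. Then $G$ has no nontrivial cocharacter over $F$, so only the basic element of $B(G, \{\mu\})$ can contribute. In the example of degree $8$ computed in \cite[\S 5]{HN}, the maximal acceptable element has Newton point
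$$(\tfrac12, \tfrac12, 0, 0, 0, -\tfrac13, -\tfrac13, -\tfrac13).$$
It is represented in the admissible set, but every semisimple twisted orbital integral of a central function along this class is zero.
\end{example}

\end{document}
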